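\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{remark}[theorem]{Remark}
}

\begin{document}

\title{Complex surfaces with infinite fundamental group and no finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is infinite and has no non-trivial finite quotients. Thus a smooth projective variety with trivial \'etale fundamental group need not be simply connected, which answers a question going back to Serre. The group comes from a locally $\rm CAT(0)$ orbifold metric on a simply connected projective variety. We construct as well a smooth projective surface that is not aspherical and has a Galois conjugate with a locally $\rm CAT(-1)$ metric.
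\end{abstract}

\tableofcontents

\section{Introduction}

In this article we use singular metrics of non-positive curvature to construct projective varieties whose topology is not seen by their finite covers. The main result is Theorem \ref{main}: {\it there is a smooth projective surface whose fundamental group is infinite and has no proper subgroup of finite index.}

Two examples explain the method. The quotient of a flat elliptic curve by $z\mapsto -z$ is a sphere with four conical points of angle $\pi$. If we give these points an orbifold multiplicity $m\ge 2$, the angle in the orbifold charts becomes $m\pi$, and the orbifold is non-positively curved. The same happens in dimension two. Panov \cite{P} considers a polyhedral K\"ahler metric on $\mathbb CP^2$ with angle $\pi$ along the six lines of the complete quadrilateral, and proves that it is locally $\rm CAT(0)$ for every admissible choice of multiplicities. Nothing in these examples requires the multiplicities to be even. For odd ones the curvature bound still shows that the orbifold fundamental group is infinite, although the natural homomorphism to the crystallographic group no longer exists. It is suggested in \cite{P} that the orbifolds constructed there are finite quotients of manifolds. We will see that in higher dimensions an orbifold of this kind may have no finite covers at all.

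Let us fix the notation. For a complex manifold $X$ with a smooth divisor $D$, possibly disconnected, $(X,D,m)$ denotes the orbifold with multiplicity $m$ along $D$. Its fundamental group is the quotient of $\pi_1(X\setminus D)$ by the $m$-th powers of all {\it meridians}, i.e., of small loops around $D$. Covers of manifolds and orbifolds are connected, and they are unramified unless we say that they are branched.

\subsection{Local constructions of $\rm CAT(0)$ metrics}

A cover of a non-positively curved manifold branched along a totally geodesic submanifold of codimension two is locally $\rm CAT(0)$ by a theorem of Gromov \cite{Gr}. We need two variations of this fact. In the first one the conical angle may be an odd multiple of $\pi$.

\begin{theorem}\label{half}
Let $N$ be a complete simply connected Riemannian manifold of non-positive curvature, and let $s$ be an isometric involution of $N$ whose fixed set $B$ has codimension two. For every $m\ge 3$ the cyclic $m$-fold cover of $N/s$ branched along $B$ is locally $\rm CAT(0)$.
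\end{theorem}

In constant curvature such spaces appear in the work of Gromov and Thurston \cite{GT}, and they can be glued from convex wedges. Our $N$ will be a symmetric space of rank two, which has no totally geodesic hypersurfaces to glue along.

The second variation concerns the complex hyperbolic plane $\mathbb B^2$, with curvature normalized to lie in $[-4,-1]$. By a {\it line} we mean a complex geodesic. The abelian cover branched along two lines that cross non-orthogonally is not locally $\rm CAT(0)$, see \cite{CD}, \cite{P}. This can be corrected inside a large ball.

\begin{theorem}\label{twolines}
Let $L_1,L_2\subset\mathbb B^2$ be distinct lines through a point $p$. There exist $R>0$, depending only on the angle between the lines, and a length metric on $\mathbb B^2$ with the following properties. It induces the usual topology, it is the standard metric outside the $R$-ball around $p$, and its pullback to the $\mathbb Z_2^2$-cover branched along $L_1$ and $L_2$ is locally ${\rm CAT}(-\frac12)$.
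\end{theorem}

\subsection{Orbifolds and complex surfaces}

{\bf Varieties without finite covers.} We apply Theorem \ref{half} to the symmetric space of $SO(n,2)$ and to a reflection in an arithmetic lattice.

\begin{theorem}\label{orbifold}
For every $n\ge 7$ there exist a simply connected smooth projective variety $X$ of dimension $n$ and a smooth divisor $D\subset X$ such that for every odd $m\ge3$ the following holds.

1) The orbifold $(X,D,m)$ has a locally $\rm CAT(0)$ metric. Its universal cover is a contractible complex manifold, and its fundamental group $G_m$ is infinite.

2) The group $G_m$ has no non-trivial finite quotients.
\end{theorem}

A standard argument replaces the orbifold by a surface with the same fundamental group.

\begin{theorem}\label{main}
There exists a smooth complex projective surface $S$ such that $\pi_1(S)$ is infinite and has no non-trivial finite quotients. One can choose $S$ so that $\pi_1(S)$ acts properly and cocompactly on a $\rm CAT(0)$ space and the universal cover of $S$ contains no compact curves.
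\end{theorem}

The \'etale fundamental group of $S$ is trivial. Finitely generated linear groups are residually finite, so every finite-dimensional representation of $\pi_1(S)$ over any field is trivial too.

The question of how much of the fundamental group of a smooth variety can be lost in its profinite completion is due to Serre. Toledo \cite{To} found the first projective manifolds whose fundamental groups are not residually finite, and other examples were given by Catanese and Koll\'ar \cite{CK} and by Nori. All these groups map onto infinite linear groups, and the existence of an infinite K\"ahler group without finite quotients remained a problem, see \cite{ABCKT}, \cite{Ko}.

Toledo's construction is the closest to ours. He removes a totally geodesic divisor from a compact quotient of the same symmetric space. A power of the meridian then dies in all finite quotients, by a phenomenon discovered by Deligne \cite{De} and extended to cocompact lattices by Raghunathan \cite{Ra}. We borrow this idea. What we add is a way to get rid of the lattice while keeping the group infinite. The divisor is chosen to be a mirror, so that by the normal subgroup theorem of Margulis the meridians generate a subgroup of finite index. The multiplicity is chosen to be odd, so that the meridians themselves die in finite quotients. The $\rm CAT(0)$ metric shows that the group does not collapse.

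{\bf Conjugate complex surfaces.} For a projective variety $Y$ and a field automorphism $\sigma$ of $\mathbb C$, let $Y^\sigma$ be the variety obtained by applying $\sigma$ to the equations of $Y$. Serre \cite{Se} showed that $Y$ and $Y^\sigma$ may have different fundamental groups, and this happens even for locally symmetric varieties \cite{MS}. The conjugates of such varieties are again locally symmetric \cite{Ka}, hence aspherical. See \cite{Ca} for a survey of aspherical varieties and of the Galois action on them. With Theorem \ref{twolines} we prove that in general asphericity is not preserved.

\begin{theorem}\label{conjugate}
There exist a smooth projective surface $Y$ and an automorphism $\sigma$ of $\mathbb C$ such that $Y$ is not aspherical, while $Y^\sigma$ has a locally $\rm CAT(-1)$ metric and so is of type $K(\pi,1)$.
\end{theorem}

The two surfaces are branched covers of ball quotients, of the kind studied by Zheng \cite{Zh} and by Stover and Toledo \cite{ST}. The branch curve in one of them contains a geodesic triangle, and conjugation changes the angles so that no such triangle can exist in the other. The same triangle gives the following. Recall that a subgroup is {\it separable} if it is an intersection of subgroups of finite index.

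\begin{theorem}\label{separable}
There exists a compact quotient of $\mathbb B^2$ whose fundamental group contains a quasiconvex subgroup that is not separable.
\end{theorem}

Sections \ref{sec:twolines} and \ref{sec:conjugate} are not used in the proof of Theorem \ref{main}.

\section{Generalities about $\rm CAT(\kappa)$ spaces and orbifolds}

Our reference for $\rm CAT(\kappa)$ spaces is \cite{BH}. A branched cover always carries the pullback length metric, in which a path has the same length as its projection. The first theorem is from Section 4.4 of \cite{Gr}; for detailed proofs see \cite{A1}, \cite{A2}.

\begin{theorem}\label{gromov}{\bf (Gromov.)}
Let $Z$ be a complete $\rm CAT(\kappa)$ space, $\kappa\le 0$, let $B\subset Z$ be a non-empty closed convex subset, and let $Z'\to Z\setminus B$ be a covering, finite or infinite. Then the branched cover $Z'\cup B$ is $\rm CAT(\kappa)$.
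\end{theorem}

Call a geodesic triangle {\it thin} if its angles do not exceed the angles of its Euclidean comparison triangle. A triangle that satisfies the $\rm CAT(0)$ inequality is thin, and a geodesic space in which all triangles are thin is $\rm CAT(0)$ (\cite{BH}, II.1.7). We will use Alexandrov's gluing lemma (\cite{BH}, II.4.10).

\begin{lemma}\label{gluing}
Suppose that a geodesic from a vertex of a triangle to a point of the opposite side cuts it into two thin triangles. Then the triangle is thin.
\end{lemma}

A locally $\rm CAT(0)$ metric on an orbifold is a compatible system of invariant locally $\rm CAT(0)$ length metrics on its charts. The next theorem is proved in Chapter III.$\mathcal G$ of \cite{BH}.

\begin{theorem}\label{haefliger}{\bf (Gromov, Haefliger.)}
The universal cover of a compact connected orbifold with a locally $\rm CAT(0)$ metric is a manifold. It is a complete $\rm CAT(0)$ space, in particular it is contractible. The orbifold fundamental group acts on it properly and cocompactly by isometries.
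\end{theorem}

{\bf From orbifolds to surfaces.} It is well known that fundamental groups of projective orbifolds are fundamental groups of projective manifolds. Here is the version we need.

\begin{proposition}\label{surface}
Let $X$ be a smooth projective variety of dimension $n\ge2$ with a smooth divisor $D$. Suppose that the universal cover $\widetilde X$ of $(X,D,m)$ is a contractible manifold, and let $G$ be the orbifold fundamental group. Then there is a smooth projective surface $S$ with $\pi_1(S)\cong G$ whose universal cover contains no compact curves.
\end{proposition}

{\bf Proof.} Let $\widetilde D\subset\widetilde X$ be the reduced preimage of $D$. The line bundle $\mathcal L=\mathcal O(\widetilde D)$ is $G$-equivariant, and $\mathcal L^m$ is the pullback of $\mathcal O(D)$. The stabilizer $\mathbb Z_m$ of a point of $\widetilde D$ acts faithfully on the fiber of $\mathcal L$.

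Let $\widetilde W\to\widetilde X$ be the $\mathbb CP^3$-bundle of lines in $\mathcal O\oplus\mathcal O\oplus\mathcal L\oplus\mathcal L$, and put $W=G\backslash\widetilde W$. This is a compact normal complex space of dimension $n+3$. Raising the four homogeneous coordinates to the power $m$ gives a finite map from $W$ to the bundle of lines in $\mathcal O\oplus\mathcal O\oplus\mathcal O(D)\oplus\mathcal O(D)$ over $X$. Hence $W$ is projective.

The points of $\widetilde W$ with non-trivial stabilizer lie over $\widetilde D$ and form two projective lines in each fiber. So they have complex codimension $3$. Their complement $\widetilde W^\circ$ is simply connected and $G$ acts on it freely. Therefore $W^\circ=G\backslash\widetilde W^\circ$ is a smooth quasi-projective variety with fundamental group $G$.

Embed $W$ in a projective space, and let $S$ be its intersection with $n+1$ general hypersurfaces of degree $n$. Since $W\setminus W^\circ$ has dimension at most $n$, $S$ is a smooth projective surface contained in $W^\circ$. By the Lefschetz theorem for quasi-projective varieties (\cite{GM}, Part II), $\pi_1(S)\to\pi_1(W^\circ)$ is an isomorphism.

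The map $S\to X$ is finite. Indeed, suppose that $S$ meets a given fiber of $W\to X$ in a set of positive dimension. Then one of the first three hypersurfaces contains a positive-dimensional component of the intersection of this fiber with the preceding hypersurfaces. This imposes at least $n+1$ conditions on a form of degree $n$, while the fibers depend on $n$ parameters only.

So a compact curve in the universal cover $\widetilde S\subset\widetilde W^\circ$ would project to a compact curve in $\widetilde X$. The pullback of an ample class of $X$ would be positive on it, which is impossible since $\widetilde X$ is contractible.

\hfill $\square$

\section{Curvature of branched covers}

In this section we prove Theorems \ref{half} and \ref{twolines}. For the first one we compare the $m$-fold cover with the infinite cyclic cover, to which Theorem \ref{gromov} applies. A triangle lifts to the infinite cover unless it winds around the branch locus, and Lemma \ref{winding} controls the winding. For the second one we let the lines drift apart slowly as the distance to $p$ decreases.

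\subsection{Proof of Theorem \ref{half}}

Fix $b\in B$. In normal coordinates centered at $b$ we have $N=\mathbb R^k\times\mathbb C$, $s(y,w)=(y,-w)$, and $B=\{w=0\}$. The submanifold $B$ is totally geodesic and convex.

\begin{lemma}\label{winding}
There is $r>0$ such that along any geodesic segment of $N$ that lies in the $r$-ball around $b$ and misses $B$, the increment of $\arg w$ is less than $\frac{3\pi}2$ in absolute value.
\end{lemma}

{\bf Proof.} Suppose that there are geodesics $c_j\colon[0,1]\to N\setminus B$ that converge to $b$ and violate the bound. Let $\delta_j\to0$ be their lengths and put $w_j=w\circ c_j$. Since $B$ is totally geodesic, the Christoffel symbols with upper index $w$ and two lower indices $y$ vanish on $B$. So the geodesic equation gives
$$|\ddot w_j|\le C(\delta_j^2|w_j|+\delta_j|\dot w_j|).$$
Multiply $w_j$ by a positive constant so that $\max(|w_j|+|\dot w_j|)=1$. A subsequence then converges in $C^1$ to a non-zero affine function $\alpha+\beta t$. If $\beta=0$, the increment of $\arg w_j$ tends to zero, a contradiction.

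Let $\beta\ne0$. For large $j$ every vector $\dot w_j(t)$, and so every chord $w_j(t')-w_j(t)$ with $t<t'$, makes an angle less than $\frac\pi4$ with $\beta$. By symmetry we may assume that $\arg w_j$ starts at $\theta$ and has increment at least $\frac{3\pi}2$. For $\psi\in[\theta+\pi,\theta+\frac{3\pi}2]$ let $t<t'$ be the first moments at which $\arg w_j$ equals $\psi-\pi$ and $\psi$. The corresponding chord has argument $\psi$. So a closed arc of length $\frac\pi2$ lies in an open arc of the same length, which is absurd.

\hfill $\square$

{\bf Proof of Theorem \ref{half}.} Let $N_\infty$ be the union of $B$ with the universal cover of $N\setminus B$. It is $\rm CAT(0)$ by Theorem \ref{gromov}. The involution $s$ lifts to an isometry $a$ of $N_\infty$ that fixes $B$ and adds $\pi$ to $\arg w$. The cover in the theorem is $N_m=N_\infty/\langle a^m\rangle$. This is a proper geodesic space, locally isometric to $N$ outside $B$. It remains to consider a neighborhood of $b$. Below, geodesics are length minimizing.

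{\it Step 1. A geodesic triangle or bigon in $N_m$ that meets $B$, or is contractible in $N_m\setminus B$, lifts to a geodesic triangle or bigon in $N_\infty$.} In the second case we lift it as a loop. In the first case we lift separately each open arc lying outside $B$. Since $a$ fixes $B$, the projection $N_\infty\to N_m$ preserves distances to points of $B$, so these arcs form a closed curve whose sides have the original lengths. The projection does not increase distances, hence in both cases the lifted sides are geodesics.

It follows that such a triangle satisfies the $\rm CAT(0)$ inequality, and that the sides of such a bigon coincide. Applying this to triangles with a vertex at $b$, we see that balls around $b$ are convex. Let $U\subset N_m$ be such a ball, of radius less than the number $r$ of Lemma \ref{winding}.

{\it Step 2. Geodesics in $U$ are determined by their ends.} By Step 1 we only have to consider bigons that miss $B$. The increment of $\arg w$ along such a bigon is a multiple of $m\pi$. By Lemma \ref{winding} its absolute value is less than $3\pi\le m\pi$. So it is zero, the bigon is contractible in $N_m\setminus B$, and Step 1 applies. As $N_m$ is proper, geodesics in $U$ also depend continuously on their ends.

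{\it Step 3. Every triangle $xyz$ in $U$ is thin.} By Step 1 we may assume that it misses $B$. Join $x$ by geodesics to all points of $[yz]$. If none of them meets $B$, they contract the triangle in $N_m\setminus B$, and it is thin by Step 1. Otherwise one of them meets $B$ and cuts $xyz$ into two triangles. Both are thin by Step 1, and we apply Lemma \ref{gluing}.

\hfill $\square$

\subsection{\label{sec:twolines}Proof of Theorem \ref{twolines}}

In polar coordinates at $p$ the metric of $\mathbb B^2$ is
$$g=dr^2+\sinh^2r\;h+\sinh^2r\cosh^2r\;\eta^2,$$
where $\eta$ is the standard contact form on $S^3$ and $h$ is the pullback of the metric of curvature $4$ on $\mathbb CP^1$. The lines correspond to points $p_1,p_2\in\mathbb CP^1$.

Take a one-parameter group of rotations that moves $p_2$ in unit time to the antipode of $p_1$, along an arc that misses $p_1$. Cut off its Hamiltonian so that it vanishes near $p_1$ and is unchanged near this arc. The new Hamiltonian flow lifts to a flow $\phi_t$ on $S^3$ that preserves $\eta$. For $t\in[0,1]$ the tensor $h_t=\phi_t^*h$ is pulled back from $\mathbb CP^1$ and equals $h$ near the fibers over $p_1$ and $p_2$. Replacing $h$ by $h_t$ in the formula for $g$ we get the metric $g_t=\phi_t^*g$, which is isometric to $g$. The isometry $\phi_1$ takes $L_1,L_2$ to two orthogonal lines.

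Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put
$$g'=dr^2+\sinh^2r\;h_{\chi(r/R)}+\sinh^2r\cosh^2r\;\eta^2.$$
Consider a point with $r=r_0\in[\frac R2,R]$ and put $t_0=\chi(r_0/R)$. Let $\theta_1,\theta_2$ be a local orthonormal coframe of $h_{t_0}$ on $\mathbb CP^1$. Then
$$dr,\quad \sinh r\;\theta_1,\quad\sinh r\;\theta_2,\quad\sinh r\cosh r\;\eta$$
is an orthonormal coframe of $g_{t_0}$. Since $d\eta=\pm2\theta_1\wedge\theta_2$, its structure functions and their derivatives are uniformly bounded for $r\ge1$. The components of $g'-g_{t_0}$ in this coframe are the components of $h_{\chi(r/R)}-h_{t_0}$ in the coframe $\theta_1,\theta_2$. They vanish for $r=r_0$, and their derivatives of order one and two are $O(1/R)$. So for large $R$ the sectional curvature of $g'$ is at most $-\frac12$ outside $p$.

The metrics $g'$ and $g$ coincide near $L_i\setminus\{p\}$, so the lines remain totally geodesic. By Theorem \ref{gromov} the branched cover is locally ${\rm CAT}(-\frac12)$ outside the preimage of $p$. A neighborhood of $p$ is isometric to a ball in $\mathbb B^2$ with the lines $z_1=0$ and $z_2=0$. Its double cover $z_1=t^2$ is $\rm CAT(-1)$. The preimage of the second line is the fixed set of the isometry $(t,z_2)\mapsto(t,-z_2)$, so it is convex, and we apply Theorem \ref{gromov} once more.

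\hfill $\square$

\section{Construction of varieties without finite covers}

\subsection{The variety $X$ and the divisor $D$}

Let $F=\mathbb Q(\sqrt2)\subset\mathbb R$ and $n\ge7$. Consider the quadratic form
$$q=x_1^2+\dots+x_n^2-\sqrt2\,(x_{n+1}^2+x_{n+2}^2).$$
It has signature $(n,2)$, and it is definite at the second real place of $F$. Let $\Omega$ be one of the two components of the space of oriented negative planes in $\mathbb R^{n+2}$. This is a Hermitian symmetric space of non-compact type, of rank two and complex dimension $n$. The subgroup $O^+(n,2)$ that preserves this component acts on it by holomorphic isometries. If $q(v)>0$, the reflection in $v$ belongs to $O^+(n,2)$. Its fixed set $\Omega_v$ consists of the planes orthogonal to $v$. It is a totally geodesic complex hypersurface.

Let $\Gamma_0$ be the group of matrices in $O^+(n,2)$ with entries in $\mathbb Z[\sqrt2]$ that are congruent to $1$ modulo $3$. It is torsion free by Minkowski's lemma, and it lies in the identity component $SO^+(n,2)$. Since $q$ is anisotropic over $F$, it is a cocompact lattice. The reflection $s$ that changes the sign of $x_1$ normalizes $\Gamma_0$. Put $\Gamma_1=\Gamma_0\cup\Gamma_0s$, and let $\Gamma\subset\Gamma_1$ be the subgroup generated by all elements that have a fixed point in $\Omega$.

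\begin{lemma}\label{variety}
1) Every non-trivial stabilizer of a point of $\Omega$ in $\Gamma_1$ is generated by the reflection in a vector $v\in F^{n+2}$ with $q(v)>0$.

2) The group $\Gamma$ has finite index in $\Gamma_1$.

3) The quotient $X=\Gamma\backslash\Omega$ is a simply connected smooth projective variety. The mirrors $\Omega_v$ of the reflections in $\Gamma$ are pairwise disjoint, and their image is a smooth divisor $D\subset X$.
\end{lemma}

{\bf Proof.} 1) A stabilizer is finite, so it meets $\Gamma_0$ trivially. If it is non-trivial, it is generated by an involution $t\equiv s$ modulo $3$. The idempotent $(1-t)/2$ has the same rank as its reduction modulo $3$, so this rank is one. Hence $t$ is the reflection in a vector $v\in F^{n+2}$. It preserves a negative plane together with its orientation, so it is the identity on this plane. Thus $v$ is orthogonal to the plane, and $q(v)>0$.

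2) By the normal subgroup theorem of Margulis (\cite{Ma}, Chapter IV), a normal subgroup of a lattice in a connected simple Lie group with finite center and of rank at least two is finite or has finite index. We apply this to $\Gamma\cap\Gamma_0\subset\Gamma_0$. If this subgroup were finite, it would be trivial, and we would have $\Gamma=\{1,s\}$. Then $\Gamma_0$ would preserve the mirror of $s$. This contradicts cocompactness, since the distance to the mirror is unbounded.

3) By 1) the mirrors are disjoint, and near a mirror the map $\Omega\to X$ has the form $(y,w)\mapsto(y,w^2)$. So $X$ and $D$ are smooth. The compact manifold $(\Gamma\cap\Gamma_0)\backslash\Omega$ has ample canonical bundle, and $X$ is its quotient by an involution, so $X$ is projective. Finally, $\Omega$ is simply connected and $\Gamma$ is generated by elements with fixed points. Hence $X$ is simply connected \cite{Ar}.

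\hfill $\square$

\subsection{Central extensions of arithmetic groups}

Fix a mirror $\Omega_v$. The restriction of $q$ to $v^\perp$ is a form over $F$ in $n+1\ge8$ variables. It has signature $(n-1,2)$ at the first real place and is definite at the second. Let $\mathbf H$ be its spin group, an absolutely almost simple and simply connected algebraic group over $F$. Its group of adelic points is
$$\mathbf H(\mathbb A)=H\times K\times\mathbf H(\mathbb A_f),$$
where $H={\rm Spin}(n-1,2)$ is connected, $K={\rm Spin}(n+1)$, and $\mathbb A_f$ denotes the finite adeles. The group $H$ acts on $\Omega$ through $SO^+(n-1,2)$ and preserves $\Omega_v$.

\begin{lemma}\label{tube}
The group $H$ acts transitively on the boundary $P$ of the $\varepsilon$-neighborhood of $\Omega_v$. An orbit map induces an isomorphism $\pi_1(H)\to\pi_1(P)\cong\mathbb Z$, and $\pi_1(P)$ is generated by a circle going once around $\Omega_v$.
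\end{lemma}

{\bf Proof.} The exponential map identifies $P$ with the normal circle bundle of the contractible manifold $\Omega_v$. The normal space at a plane $W\in\Omega_v$ is ${\rm Hom}(W,\mathbb Rv)$. The stabilizer of $W$ in $SO^+(n-1,2)$ is $SO(n-1)\times SO(2)$, and it acts on this space through the standard representation of $SO(2)$. So $H$ is transitive on $P$, and the stabilizer of a point is the preimage ${\rm Spin}(n-1)$ of $SO(n-1)$. This group is connected and simply connected.

\hfill $\square$

We need two results from the theory of arithmetic groups.

\begin{theorem}\label{csp}{\bf (Kneser \cite{Kn}, Prasad and Rapinchuk \cite{PR}.)}

1) Every arithmetic subgroup of $\mathbf H(F)$ is a congruence subgroup.

2) The classes of topological central extensions of $\mathbf H(\mathbb A)$ by $\mathbb R/\mathbb Z$ that split over $\mathbf H(F)$ form a group of order at most two.
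\end{theorem}

The group in 2) is the absolute metaplectic kernel. By the main theorem of \cite{PR} it embeds in the dual of the group of roots of unity of $F$, which is $\{\pm1\}$. As for 1), Kneser proves that the congruence kernel is central for spin groups of forms in at least $8$ variables and of real rank at least two. It is then dual to the metaplectic kernel relative to the archimedean places. The latter is trivial by the same theorem of \cite{PR}, because the real group $H$ is not simply connected. See also the survey \cite{PR2}.

The next proposition is the form of the theorem of Deligne and Raghunathan that we use. The argument is Deligne's \cite{De}, and we include it for completeness.

\begin{proposition}\label{deligne}
Let $m$ be odd, and let $H_m\to H$ be the connected $m$-fold cover, with kernel $Z\cong\mathbb Z_m$. Let $\Lambda_m\subset H_m$ be the preimage of an arithmetic subgroup $\Lambda\subset\mathbf H(F)$. Then every subgroup of finite index in $\Lambda_m$ contains $Z$.
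\end{proposition}

{\bf Proof.} Among the intersections of $Z$ with subgroups of finite index there is a smallest one, $Z_0$. We replace $H_m$ by $H_m/Z_0$, which is again a connected cover of odd degree. So we may assume that some subgroup of finite index in $\Lambda_m$ meets $Z$ trivially, and we have to prove that $m=1$.

Let $A\subset H_m$ be the preimage of $\mathbf H(F)$. It commensurates $\Lambda_m$, so the subgroups of finite index in $\Lambda_m$ form a base of neighborhoods of $1$ for a group topology on $A$. In the same way $\Lambda$ defines a topology on $\mathbf H(F)$. By our assumption $A\to\mathbf H(F)$ is a local isomorphism with kernel $Z$. By Theorem \ref{csp} 1) and strong approximation, the completion of $\mathbf H(F)$ is $\mathbf H(\mathbb A_f)$. So the completion of $A$ is a topological central extension
$$1\to Z\to\widehat A\to\mathbf H(\mathbb A_f)\to1.$$
Consider the group
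$$E=(H_m\times K\times\widehat A)\,/\,\{(z,1,z):z\in Z\}.$$
It is a central extension of $\mathbf H(\mathbb A)$ by $Z$, and its restriction to $H$ is $H_m$. The diagonal homomorphism $A\to E$ is trivial on $Z$. Hence $E$ splits over $\mathbf H(F)$.

Choose an embedding $Z\to\mathbb R/\mathbb Z$. The induced extension by $\mathbb R/\mathbb Z$ has order dividing $m$. By Theorem \ref{csp} 2) its order also divides $2$, so it is trivial. Restricting to $H$, we conclude that the embedding $Z\to\mathbb R/\mathbb Z$ extends to a character of $H_m$. A connected semisimple Lie group has no non-trivial characters. Thus $m=1$.

\hfill $\square$

\subsection{Proof of Theorems \ref{orbifold} and \ref{main}}

{\bf Proof of Theorem \ref{orbifold}.} Take $X$ and $D$ from Lemma \ref{variety}, with the metric induced from $\Omega$.

1) Outside $D$ the metric is Riemannian of non-positive curvature. Near a point of $D$ the space $X$ is isometric to an open subset of $\Omega/t$, where $t$ is a reflection. An orbifold chart is the cyclic $m$-fold cover of this subset branched along the mirror. It is locally $\rm CAT(0)$ by Theorem \ref{half}. By Theorem \ref{haefliger} the universal cover of $(X,D,m)$ is a contractible complex manifold. A closed manifold of positive dimension is not contractible, so $G_m$ is infinite.

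2) Consider a component of $D$, a meridian $\mu$ of it, and a mirror $\Omega_v$ that covers it. Let $\mathbf H$ and $H$ be as above. Since $\Gamma$ is an arithmetic lattice by Lemma \ref{variety} 2), there is an arithmetic subgroup $\Lambda\subset\mathbf H(F)$ whose image in $SO^+(n,2)$ lies in $\Gamma$. The group $\Lambda$ is discrete in $H$. So $\pi_1(\Lambda\backslash H)$ is the preimage $\widetilde\Lambda$ of $\Lambda$ in the universal cover of $H$. Let $c\in\widetilde\Lambda$ be a generator of $\pi_1(H)$.

The mirrors are disjoint and $\Gamma$ is cocompact, so the distances between distinct mirrors are bounded away from zero. Hence for small $\varepsilon$ the hypersurface $P$ of Lemma \ref{tube} meets no mirror. An orbit map $H\to P$ then induces a map $\Lambda\backslash H\to X\setminus D$ and a homomorphism
$$\widetilde\Lambda\to\pi_1(X\setminus D)\to G_m.$$
A circle going once around $\Omega_v$ projects to a circle going twice around $D$. So by Lemma \ref{tube} the image of $c$ is conjugate to $\mu^{\pm2}$. In particular $c^m$ is sent to $1$, and the homomorphism factors through $\widetilde\Lambda/\langle c^m\rangle=\Lambda_m$.

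Let $f$ be a homomorphism from $G_m$ to a finite group. By Proposition \ref{deligne} its composition with $\Lambda_m\to G_m$ is trivial on $c$, so $f(\mu)^2=1$. We also have $f(\mu)^m=1$, and $m$ is odd. Therefore $f(\mu)=1$. This holds for every component of $D$. The quotient of $G_m$ by the normal closure of all meridians is $\pi_1(X)$, which is trivial. Hence $f$ is trivial.

\hfill $\square$

{\bf Proof of Theorem \ref{main}.} Apply Proposition \ref{surface} to any of the orbifolds of Theorem \ref{orbifold}. We get a surface $S$ with $\pi_1(S)\cong G_m$ and with no compact curves in its universal cover. The action of $G_m$ on a $\rm CAT(0)$ space is given by Theorem \ref{haefliger}.

\hfill $\square$

\begin{remark}
A finite subgroup of $G_m$ fixes a point of the universal cover, so the maximal order of such a subgroup is $m$. Thus we get infinitely many different groups. They all have torsion, so the surfaces $S$ are not aspherical. We do not know whether an aspherical smooth projective variety of positive dimension can have trivial \'etale fundamental group. The parity of $m$ is essential: for even $m$ the group $G_m$ maps onto the residually finite group $G_2=\Gamma$.
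\end{remark}

\section{\label{sec:conjugate}Construction of conjugate surfaces}

\subsection{Ball quotients with three involutions}

Let $\zeta=e^{2\pi i/5}$ and $\varphi=2\cos\frac\pi5$. Fix an automorphism $\sigma$ of $\mathbb C$ with $\sigma(\zeta)=\zeta^2$. Consider the Hermitian form on $\mathbb Z[\zeta]^3$ whose matrix in the basis $e_1,e_2,e_3$ is
$$\begin{pmatrix}2&-\varphi&-\varphi\\-\varphi&2&0\\-\varphi&0&2\end{pmatrix}.$$
It has signature $(2,1)$ and its conjugate under $\sigma$ is definite. So its group of automorphisms is a cocompact arithmetic lattice in $U(2,1)$. The lattice contains the reflections $r_i(x)=x-\langle x,e_i\rangle e_i$, which satisfy
\begin{equation}\label{coxeter}
r_i^2=(r_1r_2)^5=(r_1r_3)^5=(r_2r_3)^2=1.
\end{equation}
Their mirrors cut out of the real hyperbolic plane in $\mathbb B^2$ a triangle $T$ with angles $\frac\pi5,\frac\pi5,\frac\pi2$.

For $k\ge4$ let $\Pi_k$ be the principal congruence subgroup of level $k!$. It acts freely on the ball, and $M_k=\Pi_k\backslash\mathbb B^2$ is a smooth projective surface. The next lemma is contained in the theory of conjugates of arithmetic varieties \cite{Ka}, \cite{MS}. We give a direct proof.

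\begin{lemma}\label{systole}
The surfaces $M_k^\sigma$ are ball quotients. The injectivity radii of $M_k$ and of $M_k^\sigma$ tend to infinity with $k$.
\end{lemma}

{\bf Proof.} Ampleness of the canonical bundle and the equality $c_1^2=3c_2$ are preserved by $\sigma$. So $M_k^\sigma=\Pi_k'\backslash\mathbb B^2$ by Yau's theorem \cite{Ya}, where the groups $\Pi'_k\subset PU(2,1)$ form a decreasing sequence of normal subgroups of finite index in $\Pi_4'$. The intersection of the groups $\Pi_k$ is trivial, and it is enough to prove the same for $J=\bigcap\Pi_k'$.

Let $g$ be a unitary transformation defined over $\mathbb Q(\zeta)$. The surface $V=(\Pi_4\cap g^{-1}\Pi_4g)\backslash\mathbb B^2$ has two covering maps to $M_4$, induced by $1$ and by $g$. Conjugation by $g$ preserves the congruence topology. So a finite cover of $V$, viewed as a cover of $M_4$, is dominated by some $M_k$ for the first map if and only if this holds for the second, and it does hold for $V$ itself. These properties are algebraic, so they pass to $V^\sigma$. Write $V^\sigma=\Delta\backslash\mathbb B^2$, with the two maps induced by $1$ and by $g'\in PU(2,1)$. Then the subgroups of $\Delta$ that contain some $\Pi_k'$ are the same as those that contain some $g'^{-1}\Pi'_kg'$, and $\Delta$ is one of them. Intersecting all these subgroups we get $J=g'^{-1}Jg'$.

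As $g$ varies, $V$ has infinitely many different images in $M_4\times M_4$. Hence the elements $g'$ lie in infinitely many double cosets of $\Pi_4'$. So the normalizer of $J$ is a closed subgroup that contains a lattice with infinite index, and it is not discrete. By the Borel density theorem its Lie algebra is an ideal. Therefore $J$ is a discrete normal subgroup of $PU(2,1)$, and $J=1$.

\hfill $\square$

Write $M=M_k$. The reflection $r_i$ induces an involution of $M$. Let $D_i$ be the union of the one-dimensional components of its fixed set. Then $D_i\subset M$ and $D_i^\sigma\subset M^\sigma$ are smooth totally geodesic curves, since both are fixed by involutions. In the universal cover of $M$ or of $M^\sigma$, the components of the preimage of this curve will be called {\it lines of type $i$}. Each of them is the mirror of a reflection of order two that lifts the $i$-th involution.

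\begin{lemma}\label{angles}
Two intersecting lines of types $2$ and $3$ are orthogonal. Two intersecting lines of types $1$ and $2$, or $1$ and $3$, make the angle $\frac\pi5$ in the cover of $M$ and the angle $\frac{2\pi}5$ in the cover of $M^\sigma$. In the cover of $M^\sigma$ there are no three pairwise intersecting lines of types $1,2,3$.
\end{lemma}

{\bf Proof.} Two matrices of finite order in $GL_3(\mathbb Z[\zeta])$ that are congruent modulo $k!$ have the same trace. Indeed, the difference of the traces is divisible by $k!$, and all its conjugates have absolute value at most $6$.

Suppose that lines of types $i\ne j$ meet at an angle $\theta\in[0,\frac\pi2]$ in the cover of $M$. Let $r\in\Pi_kr_i$ and $r'\in\Pi_kr_j$ be the elements that fix them. They are involutions with trace $1$, so they are the reflections in the normal vectors of the lines, and ${\rm tr}(rr')=4\cos^2\theta-1$. The product $rr'$ has a fixed point, so it has finite order, and ${\rm tr}(rr')={\rm tr}(r_ir_j)$. Hence $\theta$ is the corresponding angle of $T$.

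At a point of $D_i\cap D_j$ the product of the two involutions acts on the tangent plane with trace $2\cos2\theta$. The trace at the corresponding point of $M^\sigma$ is $\sigma(2\cos2\theta)$. Since $\sigma(2\cos\frac{2\pi}5)=2\cos\frac{4\pi}5$, the angle $\frac\pi5$ becomes $\frac{2\pi}5$, while $\frac\pi2$ is unchanged.

For three pairwise intersecting lines of types $1,2,3$ in the cover of $M^\sigma$, the Gram matrix of their unit normal vectors would have off-diagonal entries of absolute value at most $\cos\frac{2\pi}5<\frac12$. Such a matrix is positive definite, which is impossible in signature $(2,1)$.

\hfill $\square$

\begin{lemma}\label{sparse}
Fix $\rho>0$. If $k$ is large, then in the covers of both $M$ and $M^\sigma$ a closed ball of radius $\rho$ meets at most one line of each type. In the cover of $M^\sigma$ it meets at most two lines.
\end{lemma}

{\bf Proof.} Let the ball with center $x$ meet lines of types $i$ and $j$, with reflections $r$ and $r'$. Each reflection moves $x$ by at most $2\rho$. Let $e\in\{1,2,5\}$ be the order of $r_ir_j$. By (\ref{coxeter}), $(rr')^e$ is a deck transformation, and it moves $x$ by at most $20\rho$. By Lemma \ref{systole} it is trivial if $k$ is large.

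For $i=j$ this means that the lines coincide. For $i\ne j$ the group generated by $r$ and $r'$ is finite, so it has a fixed point and the lines intersect. The last claim now follows from Lemma \ref{angles}.

\hfill $\square$

\subsection{Proof of Theorems \ref{conjugate} and \ref{separable}}

The branched covers that we need are provided by the following result.

\begin{theorem}\label{stover}{\bf (Stover and Toledo \cite{ST}.)}
Let $M$ be a compact quotient of the ball by a torsion free congruence lattice defined by a Hermitian form over a CM field, and let $C\subset M$ be a smooth totally geodesic divisor. For every $d\ge2$ some finite cover of $M$ admits a cyclic $d$-fold cover branched along the preimage of $C$.
\end{theorem}

{\bf Proof of Theorem \ref{conjugate}.} Let $R$ be given by Theorem \ref{twolines} for the angles $\frac{2\pi}5$ and $\frac\pi2$. Choose $\rho$ larger than $2R$ and than the diameter of $T$, and choose $k$ as in Lemma \ref{sparse}. By Lemma \ref{angles} the curve $D_1^\sigma\cup D_2^\sigma\cup D_3^\sigma$ has only transversal double points, so the same holds for $D_1\cup D_2\cup D_3$.

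By Theorem \ref{stover} there is a finite cover $M'\to M$ that has, for each $i$, a double cover branched along the preimage of $D_i$. Let $Y\to M'$ be the fiber product of these three double covers. This is a smooth projective surface and a branched Galois cover with group $\mathbb Z_2^3$.

{\it The surface $Y^\sigma$ is negatively curved.} By Lemma \ref{sparse} the $R$-balls around the double points in $M^\sigma$ are embedded and disjoint, and each of them meets only the two branches passing through its center. Change the metric in these balls according to Theorem \ref{twolines}, and pull it back to $Y^\sigma$. By Theorems \ref{twolines} and \ref{gromov} the result is locally ${\rm CAT}(-\frac12)$. After rescaling it is locally $\rm CAT(-1)$.

{\it The surface $Y$ is not aspherical.} Its universal cover is a Galois cover $\widetilde Y\to\mathbb B^2$, branched with order two along the lines of types $1,2,3$. Let $\Phi$ be the Galois group. At most two lines pass through a point, so the stabilizers of points of $\widetilde Y$ in $\Phi$ have order at most $4$.

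By Lemma \ref{sparse} the triangle $T$ meets only the three lines that contain its sides. Take a base point inside $T$. Go within $T$ to the $i$-th side, turn around the $i$-th line, and come back. This loop defines an involution $a_i\in\Phi$. Any two of the three loops can be moved along $T$ to a neighborhood of the common vertex of the two sides, where the complement of the lines has abelian fundamental group. Hence $a_1,a_2,a_3$ commute. They induce the three generators of the Galois group of $Y\to M'$, so they generate a subgroup $\mathbb Z_2^3\subset\Phi$.

If $\widetilde Y$ were contractible, this $2$-group would have a fixed point by Smith theory (\cite{Br}, Chapter III). This is impossible, since its order is $8$.

\hfill $\square$

{\bf Proof of Theorem \ref{separable}.} Let $p_{12},p_{23},p_{31}\in M$ be the images of the vertices of $T$. The triangle lifts to every cover of $M$. So every finite cover contains points over $p_{12},p_{23},p_{31}$ such that for each $i$ the two points whose indices contain $i$ lie on the same component of the preimage of $D_i$. This property is algebraic. Hence it holds for all finite covers of $M^\sigma$ and the points $p_{ij}^\sigma$.

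Choose paths $c_i$ in $D_i^\sigma$ that form a loop $t=c_1c_2c_3$ through $p_{31}^\sigma,p_{12}^\sigma,p_{23}^\sigma$. The classes in $\pi_1(M^\sigma)$ of all such loops form the set $Q_1Q_2Q_3\,t$. Here $Q_i$ is the fundamental group of the component of $D_i^\sigma$ containing $c_i$, joined to the base point along $c_1\cdots c_{i-1}$. The subgroups $Q_i$ are quasiconvex, since the curves are compact and totally geodesic.

By the first paragraph, $Q_1Q_2Q_3\,t$ meets every normal subgroup of finite index. On the other hand it does not contain $1$. Indeed, a contractible loop would lift to three pairwise intersecting lines of types $1,2,3$, contrary to Lemma \ref{angles}. So $Q_1Q_2Q_3$ is not closed in the profinite topology.

By a theorem of Minasyan \cite{Mi}, if all quasiconvex subgroups of a hyperbolic group are separable, then every finite product of quasiconvex subgroups is closed. Hence the hyperbolic group $\pi_1(M^\sigma)$ has a quasiconvex subgroup that is not separable.

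\hfill $\square$

\begin{remark}
Together with \cite{AGM}, Theorem \ref{separable} implies that some hyperbolic group is not residually finite. We claim no priority for this consequence: to our knowledge such a group has already been announced by OpenAI. Finally, our results do not decide whether a conjugate of a simply connected smooth projective variety is always simply connected.
\end{remark}

\end{document}
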